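\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B^n}
\newcommand{\Rh}{\widehat{\mathbb R}^n}
\newcommand{\Mob}{\text{\rm M\"ob}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title[Deformations of quasiconformal mappings of the ball]{Trees of balls, zippers in space, and deformations of quasiconformal mappings of the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study whether a quasiconformal mapping of the unit ball of $\R^n$ can be reached from the identity by small changes of dilatation. For $n=2$ this follows from the measurable Riemann mapping theorem. We prove that it fails for every $n\geq 3$: the space of quasiconformal mappings of the ball, with the dilatation metric, has uncountably many components. In particular, Gehring's factorization problem for the ball has a negative answer if the partial compositions are required to have bounded dilatation.
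\end{abstract}

\maketitle

\section{Introduction}\label{1}

A quasiconformal mapping $f$ of a plane domain can be deformed to a conformal one by solving the Beltrami equation with coefficient $t\mu_f$ for $0\leq t\leq 1$ (see \cite{Ah}). Subdividing this deformation expresses $f$ as a composition of mappings with dilatation arbitrarily close to $1$, and the product of their dilatations is that of $f$. Gehring \cite{Ge3} asked whether some form of this result survives in higher dimensions, where there is no comparable existence theorem.

Fletcher and Markovic \cite{FM} factored $C^1$ diffeomorphisms of the sphere into mappings of small distortion. He and Liu \cite{HL} found quasiconformal mappings in dimension $n\geq3$ for which the product of the dilatations of the factors cannot attain the planar value; their examples still factor into mappings of small dilatation. Recently, McMillan \cite{Mc} used obstructions to piecewise linear approximation to construct indecomposable mappings of closed manifolds of dimension at least $5$, and recorded that the problem is open for mappings of the ball.

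The continuous form of the problem is stated as follows. Let $\B$ be the unit ball, let $\Rh=\R^n\cup\{\infty\}$, and let $K(f)$ denote the maximal dilatation. For $n\geq3$, we set
$$
\mathcal Q_n=\Mob\,\backslash\,\{f:\B\to\Rh \mid f \text{ is a quasiconformal embedding}\},
$$
where M\"obius transformations act by post-composition, and equip this space with the metric
$$
d([f_1],[f_2])=\log K(f_2\circ f_1^{-1}).
$$
Its planar counterpart, taken modulo conformal mappings, is the unit ball of Beltrami coefficients, which is contractible. The question is whether $\mathcal Q_n$ is connected. There is no obstruction from the isotopy class of $f$, since the rescaled mappings $x\mapsto f(tx)$ have uniformly bounded dilatation and lead to mappings that are smooth up to a small error. However, this family need not be continuous with respect to $d$.

This paper shows that $\mathcal Q_n$ is disconnected for every $n\geq3$. We construct a quasiconformal image $D$ of $\B$ that has full measure in $\Rh$, such that every embedding of $D$ with dilatation close to $1$ extends to a homeomorphism of $\Rh$. The same is true for every image of $D$ under a quasiconformal self-mapping of $\Rh$. This settles the continuous form of Gehring's problem for the ball, and also the form in which the partial compositions have dilatation bounded independently of the size of the factors. We do not decide whether a factorization exists when no such bound is imposed (see Remark \ref{scope}).

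The idea of holding the sides of a slit together by making them interlock at all scales is due to Gehring \cite{Ge2} and Thurston \cite{Th}. Thurston's zippers give isolated points in the space of Schwarzian derivatives of univalent functions. In the plane they do not obstruct factorization, because the Riemann mapping opens a zipper at no cost in dilatation. In space this is prevented by Liouville's theorem. On the other hand, a planar zipper can be undone by a quasiconformal mapping of the sphere, and so we need a topological way of interlocking. We use clasps of the kind found in Alexander's horned sphere. Bending along the intersections of round balls is a known source of wild quasiconformal embeddings of the ball; see Apanasov \cite{Ap1}, and see \cite{Ap2} for nonstandard components in the equivariant deformation theory of hyperbolic $3$-manifolds.

In Section \ref{2} we collect the required compactness theorems and verify that a uniformly separated tree of round balls is quasiconformally equivalent to $\B$ (Proposition \ref{tree}). Section \ref{3} constructs such a tree whose union $D$ has full measure (Theorem \ref{domain}). It is built from spanning forests of finer and finer lattices. Across each lattice edge that is not used, the descendants of the two ends are arranged to clasp each other, and we call such an edge a lock.

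Section \ref{4} proves that the two sides of a lock admit no small relative M\"obius motion, even after a quasiconformal change of coordinates (Proposition \ref{nomotion}). In Section \ref{5} we propagate this from large scales to small ones and obtain the extension theorem for $D$ (Theorem \ref{extension}).

Finally, Section \ref{6} deduces that $\mathcal Q_n$ has at least continuum many components (Theorem \ref{components}) and gives the consequences for factorization (Corollaries \ref{factor} and \ref{power}). We also show that Jordan domains are not dense in the Gehring--V\"ais\"al\"a space of domains quasiconformally equivalent to a ball (Corollary \ref{density}).

\section{Trees of balls}\label{2}

Throughout the paper, $n\geq3$. Quasiconformal mappings and M\"obius transformations are sense-preserving. A {\it quasiconformal ball} is the image of $\B$ under a quasiconformal embedding into $\Rh$. We write $|A|$ for Lebesgue measure and $\mathbf e_1,\dots,\mathbf e_n$ for the standard basis. Let $\mathcal F_K$ be the family of $K$-quasiconformal self-homeomorphisms $\Phi$ of $\R^n$ with $\Phi(0)=0$ and $|\Phi(\mathbf e_1)|=1$.

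We use the following standard facts. See \cite[Sections 19--21, 37]{Va} for (i), \cite{Ge1} for (ii), \cite[Chapter 11]{He} for (iii), and \cite[Sections I.4, VII.3]{Ri} for (iv).

\begin{proposition}\label{facts}
{\rm (i)} Let $g_i$ be $K$-quasiconformal embeddings of a domain $V$ under which three fixed points have uniformly separated images in the chordal metric. Then a subsequence converges locally uniformly to an embedding $g$ with $K(g)\leq\limsup K(g_i)$. For every open $V'\subset V$, each point of $g(V')$ lies in $g_i(V')$ for all large $i$ in this subsequence.

{\rm (ii)} A $1$-quasiconformal mapping of a domain is a M\"obius transformation.

{\rm (iii)} The family $\mathcal F_K$ is compact and uniformly quasisymmetric. A $K$-quasiconformal embedding $g:B(x,2r)\to\R^n$ satisfies
$(\diam g(B(x,r)))^n\leq C(n,K)|g(B(x,r))|$.

{\rm (iv)} If $g\in W^{1,n}_{\rm loc}(\R^n,\R^n)$ is nonconstant and $|Dg|^n\leq K\det Dg$ almost everywhere, then $g$ has a continuous representative, which is open and maps null sets to null sets.
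\end{proposition}

\begin{lemma}\label{liouville}
Let $\Phi_i\to\Phi$ in $\mathcal F_K$, and let $g_i$ be quasiconformal embeddings of a domain $V\subset\R^n$ with $K(g_i\circ\Phi_i^{-1})\to1$. If three fixed points have uniformly separated images under the $g_i$, then a subsequence converges locally uniformly to $m\circ\Phi$ for some $m\in\Mob$.
\end{lemma}

\begin{proof}
A subsequence converges to an embedding $g$. On each relatively compact subdomain of $\Phi(V)$, the mappings $g_i\circ\Phi_i^{-1}$ converge to $g\circ\Phi^{-1}$, which is therefore $1$-quasiconformal.
\end{proof}

We regard $B_0=\{|x|>1\}\cup\{\infty\}$ as a ball with center $0$ and radius $1$.

\begin{definition}
Consider a countable family consisting of $B_0$ and open Euclidean balls of radius at most $1$. Two members are {\it adjacent} if they intersect. The family is a {\it tree of balls} if the adjacency graph is a tree and the boundary spheres of adjacent balls cross at an angle whose cosine has absolute value at most $1/3$. It is {\it $\kappa$-separated} if the distance between any two non-adjacent balls is at least $\kappa$ times the smaller radius.
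\end{definition}

The next result is a version of the usual bending construction. We include the proof because the tree is infinite and has infinite valence.

\begin{proposition}\label{tree}
The union of a $\kappa$-separated tree of balls is the image of $B_0$ under a quasiconformal embedding whose dilatation is bounded in terms of $n$ and $\kappa$.
\end{proposition}

\begin{proof}
Give each ball its hyperbolic metric. For adjacent $B$ and $B'$, let $H(B,B')\subset B$ be the closed hyperbolic half-space with ideal boundary $\partial B\cap\overline{B'}$. For distinct neighbors $B'$ and $B''$ of $B$, the distance between these two caps is at least $\kappa/2$ times the smaller of their diameters. Hence the cross ratio $|x-y||x'-y'|/(|x-x'||y-y'|)$ is bounded below for $x,x'$ in one cap and $y,y'$ in the other. It follows that $H(B,B')$ and $H(B,B'')$ have hyperbolic distance at least some $\sigma=\sigma(\kappa)>0$. Let $G(B,B')$ be the closed $\sigma/3$-neighborhood of $H(B,B')$ in $B$.

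Send a point of $\partial B\cap\partial B'$ to $\infty$, and let $\vartheta$ be the angle about the resulting plane of codimension two. For some $0<\alpha<\pi$, and with $\sin\beta=\tanh(\sigma/3)$, we have
\begin{align*}
B&=\{0<\vartheta<\pi\}, & G(B,B')&=\{\pi/2-\beta\leq\vartheta<\pi\},\\
B'&=\{\alpha<\vartheta<\alpha+\pi\}, & G(B',B)&=\{\alpha<\vartheta\leq\alpha+\pi/2+\beta\}.
\end{align*}
The half-spaces themselves correspond to $\beta=0$. In particular,
\begin{equation}\label{apart}
(B\setminus H(B,B'))\cap(B'\setminus H(B',B))=\emptyset.
\end{equation}
Define $\phi:B\to B\cup B'$ by changing only $\vartheta$. It is the identity for $\vartheta\leq\pi/2-\beta$, the rotation by $\alpha$ for $\vartheta\geq\pi/2+\beta$, and linear in $\vartheta$ in between. Its dilatation is at most $K_0=(1+\pi/(2\beta))^{n-1}$. Its inverse is conformal outside
$$
W=\{\pi/2-\beta\leq\vartheta\leq\alpha+\pi/2+\beta\},
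$$
and we have $W\cap B\subset G(B,B')$ and $W\cap B'\subset G(B',B)$.

Enumerate the balls as $B_0,B_1,\dots$ so that each $B_i$ with $i\geq1$ has exactly one earlier neighbor $B_i^*$. Put $\Omega_i=B_0\cup\dots\cup B_i$, and let $\phi_i$ and $W_i$ be as above for the pair $(B_i^*,B_i)$. The set $G_i=G(B_i^*,B_i)$ is relatively closed in $\Omega_{i-1}$, and $B_i\setminus B_i^*$ is disjoint from $\Omega_{i-1}$. Hence $\phi_i$, extended by the identity outside $G_i$, is a homeomorphism of $\Omega_{i-1}$ onto $\Omega_i$.

For $j<i$ we have $G_i\cap W_j=\emptyset$. If $B_i^*$ is one of $B_j$ and $B_j^*$, this follows from the separation of the half-spaces in $B_i^*$. If it is adjacent to one of them, this follows from the same separation and \eqref{apart}. Otherwise it is obvious. By induction, $f_i=\phi_i\circ\dots\circ\phi_1:B_0\to\Omega_i$ is $K_0$-quasiconformal and $f_i^{-1}$ is conformal outside $W_1\cup\dots\cup W_i$.

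For the same reason, every $f_i$ fixes the points of $B_0$ whose distance from $H(B_0,B_1)$ is strictly between $\sigma/3$ and $2\sigma/3$. By Proposition \ref{facts} (i), along a subsequence $f_i$ and $f_i^{-1}$ converge to embeddings $B_0\to\bigcup_i\Omega_i$ and $\bigcup_i\Omega_i\to B_0$. These are inverse to each other.
\end{proof}

\section{A space-filling tree of balls}\label{3}

We first describe the clasp that will be copied at all scales.

\begin{definition}
Disjoint compact sets $A^+,A^-\subset\R^n$ are {\it linked} if the map $(x,y)\mapsto x-y$ from $A^+\times A^-$ to $\R^n\setminus\{0\}$ is not null-homotopic.
\end{definition}

This relation is symmetric. It is also preserved by homeomorphisms of $\R^n$, because the difference map is a homotopy equivalence from the space of pairs of distinct points to $\R^n\setminus\{0\}$.

Let $Q_\lambda=(-\lambda,\lambda)^n$, and set
\begin{align*}
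\Sigma^+&=\partial([-5,2]\times[-3,3])\times\{0\},\\
\Sigma^-&=\{x \mid x_2=0,\ \max(|x_1-2|,|x_3|,\dots,|x_n|)=3\}.
\end{align*}
The loop $\Sigma^+$ crosses the cube spanned by the $(n-2)$-sphere $\Sigma^-$ exactly once, so they are linked. We have $\mp5\mathbf e_1\in\Sigma^\pm$. Divide $\overline{Q_8}$ into
$$
P^+=\{x\in\overline{Q_8} \mid x_1\leq-4 \text{ or } \dist_\infty(x,\Sigma^+)\leq1\},\qquad P^-=\overline{Q_8}\setminus P^+,
$$
where $\dist_\infty$ refers to the maximum norm. The open $1$-neighborhood of $\Sigma^\pm$ lies in $P^\pm$. For each positive integer $q$, the points of $q^{-1}\Z^n$ in $P^\pm$ span a connected subgraph of the lattice. For $P^+$ this holds because it is a connected union of boxes with integer corners. In $P^-$, we can first increase $|x_3|$ to $8$ and then increase $x_1$ to $8$.

The construction involves three constants, chosen in this order and depending only on $n$: the number $c\in(0,1/100)$ of Lemma \ref{stems} below, an even integer $N_0\geq10^4\sqrt n/c^2$, and a large multiple $N$ of $N_0$. Put
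$$
s_k=N^{-k},\qquad R_k=\frac{cs_k}{10},\qquad t_k=\frac{c^2s_k}{1000},\qquad u_k=\frac{s_k}{N_0}.
$$
The only ball of level $0$ is $B_0$. We define the balls and the locks of level $k\geq1$ inductively. A lock of level $k$ will be an edge of the lattice $s_k\Z^n$ whose ends are the centers of two balls of radius $R_k$. Writing $D_k$ for the union of the balls of level at most $k$, we maintain the following properties.

\begin{enumerate}
\item[(a)] The balls of level at most $k$ form a finite tree of balls. Those of level $j\geq1$ have radius $R_j$ or $t_j$. Two non-adjacent balls, the higher of whose levels is $j$, have distance at least $t_j/3$.
\item[(b)] Every point of $\R^n$ is within $(2+\sqrt n)s_k$ of $D_k$.
\item[(c)] The part of a lock of level $k$ outside the two balls at its ends has distance at least $10t_k$ from all other balls of level at most $k$ and from all other locks of level $k$.
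\item[(d)] For $k\geq1$, each component of the union of the balls of level $k$ meets exactly one ball of lower level and has diameter at most $C_0s_{k-1}$. Here $C_0$ depends on $n$ but not on $N$.
\end{enumerate}

Suppose that the levels below $k$ have been constructed. We call their balls {\it old} and write $s=s_k$. Let $\psi_B$ be the signed distance to $\partial B$, negative in $B$. If $N$ is large, then (a) gives the following description of $D_{k-1}$ at the scale $s$.

\begin{enumerate}
\item[(F)] A ball $B(x,300s)$ meets at most two old balls. If it meets the boundary of an old ball $B$, then on $B(x,300s)$ the function $\psi_B$ differs by at most $s/100$ from its linear approximation at $x$. If it meets the boundaries of two old balls $B$ and $B'$, then the unit vectors $\nu=\nabla\psi_B(x)$ and $\nu'=\nabla\psi_{B'}(x)$ satisfy $|\nu\cdot\nu'|\leq0.4$.
\end{enumerate}

A {\it node} is a point $v\in s\Z^n$ with $\dist(v,D_{k-1})\geq2s$, and an {\it edge} is a segment of length $s$ between two nodes. There are finitely many of each. A {\it frontier node} is a node with a lattice neighbor that is not a node.

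For a frontier node $v$, let $B$ be a nearest old ball and let $p$ be the point of $\partial B$ nearest to $v$. Then $2s\leq|v-p|<3s$. Choose $w\in B((v+p)/2,s/100)$, and let $w^*$ be the point of $\partial B$ nearest to $w$. We call $[v,w]\cup[w,w^*]$ the {\it stem} of $v$. Both of its segments have length between $0.9s$ and $2s$. The segment $[v,w]$ has distance at least $0.9s$ from $B$, and (F) shows that the whole stem has distance at least $s$ from every other old ball. Edges also have distance at least $s$ from the old balls.

\begin{lemma}\label{stems}
For some $c\in(0,1/100)$ depending only on $n$, the points $w$ can be chosen as follows. Among the edges and the segments of the stems, any two with a common endpoint make an angle of at least $c$, and any other two have distance at least $cs$.
\end{lemma}

\begin{proof}
Choose the stems one at a time, requiring also that the stem of $v$ stay at distance at least $\lambda s$ from the other nodes. Here $\lambda$ is small and $c<\lambda/2$. At each step only a bounded number of nodes and of earlier segments are near $v$, where all edges count as earlier segments.

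If the stem passes within $\lambda s$ of a node $v'\neq v$, then $w$ is within $4\lambda s$ of a line joining $v'$ to $v$ or to the center of $B$. An earlier segment not containing $v$ has distance at least $\lambda s$ from $v$. If $[v,w]$ passes within $cs$ of it, then $w$ is within $4cs/\lambda$ of a $2$-plane containing that segment and $v$. If $[v,w]$ makes an angle less than $c$ with an edge at $v$, then $w$ is within $2cs$ of the line of that edge. If $[w,w^*]$ passes within $cs$ of an earlier segment, then $w$ is within $2cs$ of a $2$-plane containing that segment and the center of $B$.

Since $n\geq3$, these neighborhoods do not cover $B((v+p)/2,s/100)$ when $\lambda$ and $c/\lambda$ are small in terms of $n$. The angle at $w$ is always obtuse.
\end{proof}

Next we choose a spanning forest in the graph of nodes and edges. For each lock $e=[a,b]$ of level $k-1$, fix a sense-preserving similarity $T_e$ that sends $0$ to the midpoint of $e$ and $\mathbf e_1$ to a point of $e$ on the side of $b$. Its linear part is taken to be $u_{k-1}$ times a signed permutation matrix. The cube $T_e(\overline{Q_8})$ lies within $t_{k-1}$ of the midpoint. By (c), its lattice points are nodes, and none of them is a frontier node.

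Take a spanning tree of the nodes in $T_e(P^+)$. Prolong it along $e$ toward $a$ until the first frontier node is reached. By (c), the stem of that node ends on the ball centered at $a$. Do the same with $T_e(P^-)$ and $b$. The trees obtained from all locks of level $k-1$ are mutually disjoint, again by (c).

Let $Y$ consist of the nodes of these trees and all frontier nodes. Join each node outside $Y$ to a neighbor that is one step closer to $Y$ in the graph. This completes the forest. Each of its components contains exactly one frontier node. By (b), every node has graph distance at most $C(n)s_{k-1}/s$ from a frontier node. Thus every component has diameter at most $C(n)s_{k-1}$. The {\it locks of level $k$} are the edges that do not belong to the forest.

Finally, we thicken the forest and the stems. Put a {\it vertex ball} of radius $R_k$ at each node and at each point $w$. From each edge of the forest and each segment of a stem, remove the parts inside vertex balls. Along the remaining segment place {\it beads} of radius $t_k$, with equally spaced centers, so that the first and last centers are its endpoints and the spacing is between $1.4t_k$ and $1.6t_k$. The vertex balls and the beads are the balls of level $k$.

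We check the inductive properties. By Lemma \ref{stems}, points of distinct segments outside the vertex balls have distance at least $R_k\sin c\geq50t_k$. The center of a vertex ball has distance at least $cs/2$ from every segment not containing it. Therefore the only new intersections are those of consecutive beads and those of an end bead with the ball on whose boundary it is centered. The cosines of the angles have absolute value at most $0.28$ in the first case and at most $t_k/(2R_k)$ in the second. All other pairs involving a new ball have distance at least $0.4t_k$. Each component of the forest carries exactly one stem, so the adjacency graph is still a tree. This gives (a), (c), and (d), and (b) follows from the definition of a node.

We now fix $N$ so that (F) holds and
\begin{equation}\label{largeN}
(2C_0+10)s_{k+1}\leq u_k/4.
\end{equation}
Let $D=\bigcup_kD_k$ and $E=\Rh\setminus D$.

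\begin{theorem}\label{domain}
The domain $D$ is a quasiconformal ball. Its complement $E$ is a compact subset of $\R^n$ with more than one point, and $|E|=0$.
\end{theorem}

\begin{proof}
By (a), the tree is $c/300$-separated, so Proposition \ref{tree} applies. The intersection of the boundary spheres of two adjacent balls lies in $E$. By (a) and (b), every ball of radius $(3+\sqrt n)s_k$ contains a ball of radius $t_k$ in $D$. Hence $E$ has no point of density.
\end{proof}

For $k\geq1$ and $z\in s_k\Z^n$, we choose a representative $x_k(z)\in D$. If $z$ is a node, let $x_k(z)=z$. Otherwise, let $x_k(z)$ be a point within $3s_k$ of $z$ that lies at depth at least $s_k$ in a ball of level less than $k$. We take $z$ itself whenever it qualifies.

Put $r_k=t_k/4$. Two points are {\it $k$-joined} if they are connected by a path of length at most $L_0s_k$ whose $2r_k$-neighborhood lies in $D$. Here $L_0$ is given by the following lemma.

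\begin{lemma}\label{joined}
There is a constant $L_0=L_0(n)$ with the following properties.

{\rm (i)} If $z,z'$ are neighbors in $s_k\Z^n$, then either $[z,z']$ is a lock of level $k$, or $x_k(z)$ and $x_k(z')$ are $k$-joined.

{\rm (ii)} The ends of a lock of level $1$ are $1$-joined. Each end of a lock of level $k\geq2$ is $k$-joined to some $x_{k-1}(z)$.
\end{lemma}

\begin{proof}
The $2r_k$-neighborhood of an edge of the forest lies in $D$. So does that of a stem, prolonged by the length $s_k$ into its old ball.

(i) If both points are nodes, there is nothing more to prove. Otherwise, a node among them is a frontier node, and we follow its stem. It remains to join two points $x\in B$ and $x'\in B'$, at depth at least $s_k$ in old balls, with $|x-x'|\leq20s_k$. The segment $[x,x']$ will do if $B=B'$, or if one of $\partial B$ and $\partial B'$ misses $B(x,30s_k)$. In the remaining case, move both points along the vector $-100s_k(\nu+\nu')$, with $\nu$ and $\nu'$ as in (F). Since $1+\nu\cdot\nu'\geq0.6$, each point stays at depth at least $s_k/2$ in its own ball and ends deep in both balls. The two new points are then joined by a segment.

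(ii) Follow the forest and a stem into an old ball $B$. By (d), this takes a bounded number of edges, now that $N$ is fixed. If $k=1$, then $B=B_0$ for both ends, and we join them in $B_0$. Let $k\geq2$. If $B$ has level $k-1$, go to its center and then along an edge or a stem of level $k-1$ to a node. If $B$ has lower level, it contains a nearby point $z\in s_{k-1}\Z^n$ at depth at least $s_{k-1}$, and $x_{k-1}(z)=z$.
\end{proof}

\section{Rigidity of locks}\label{4}

Let $e=[a,b]$ be a lock of level $k$. Let $U_e^+$ be the union of the vertex ball at $a$ and all balls of level greater than $k$ that are connected to it through balls of level greater than $k$. Define $U_e^-$ in the same way for $b$. We call these domains the {\it sides} of $e$. They are disjoint because the adjacency graph is a tree. By (d), they lie within $2C_0s_k$ of the respective vertex balls.

\begin{lemma}\label{sides}
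We have $D\cap T_e(Q_7)\subset U_e^+\cup U_e^-$. Every point of $D$ at distance less than $u_k/4$ from $T_e(\Sigma^\pm)$ belongs to $U_e^\pm$.
\end{lemma}

\begin{proof}
Let $y\in D\cap T_e(Q_7)$. A ball containing $y$ has level greater than $k$. If its level exceeds $k+1$, pass to the ball of lower level given by (d), and repeat. We arrive at a ball $B$ of level at most $k+1$ with $\dist(y,B)\leq2C_0s_{k+1}$.

By \eqref{largeN}, $B$ meets $T_e(Q_{7.25})$. No ball of level at most $k$ and no thickened stem of level $k+1$ meets this cube. Hence $B$ belongs to the thickening of one of the spanning trees chosen in $T_e(P^+)$ and $T_e(P^-)$, and $y$ lies in the corresponding side. That tree has a node within $u_k/4$ of $y$. The second statement follows because the $1$-neighborhood of $\Sigma^\pm$ lies in $P^\pm$.
\end{proof}

After applying $T_e^{-1}$, the two vertex balls become the fixed balls $B^\pm=B(\mp N_0\mathbf e_1/2,\,cN_0/10)$, and the lattice of level $k+j$ becomes $N_0N^{-j}\Z^n$. For $j\geq1$, let $\mathcal P_j$ be the family of linked pairs $(T\Sigma^+,T\Sigma^-)$ and $(T\Sigma^-,T\Sigma^+)$. Here $T(x)=p+N^{-j}Ox$, where $p\in Q_7\cap\frac12N_0N^{-j}\Z^n$ and $O$ is a signed permutation matrix. This family is finite. A path is {\it admissible} if it lies in $Q_6$ and runs from $B(-5\mathbf e_1,1/8)$ to $B(5\mathbf e_1,1/8)$.

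\begin{definition}
A {\it lock pair} is a pair of disjoint bounded domains $U^\pm\supset B^\pm$ with the following properties, where $j_0$ and $C_1$ are the constants of Lemma \ref{limit}.
\begin{enumerate}
\item[(L1)] $Q_7\subset\overline{U^+}\cup\overline{U^-}$.
\item[(L2)] For every $j\geq j_0$ and every admissible path $\gamma$, there are $x\in\gamma$ and $(A^+,A^-)\in\mathcal P_j$ such that $A^\pm\subset B(x,C_1N^{-j})$ and $\dist(A^\pm,U^\mp)\geq N^{-j}/4$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{limit}
For suitable $j_0$ and $C_1$ depending only on $n$, the rescaled sides $(T_e^{-1}U_e^+,T_e^{-1}U_e^-)$ of every lock form a lock pair. Moreover, every sequence $(U_i^+,U_i^-)$ of rescaled sides has a subsequence for which there is a lock pair $(U^+,U^-)$ such that each compact subset of $U^\pm$ lies in $U_i^\pm$ for all large $i$.
\end{lemma}

\begin{proof}
We work in the rescaled coordinates. Property (L1) follows from Lemma \ref{sides} and the density of $D$.

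For (L2), approximate $\gamma$ by a path in the lattice of level $k+j$, staying within $C(n)N^{-j}$ of $\gamma$. For large $j$, the representatives of its vertices lie in $D\cap Q_7$. By Lemma \ref{sides}, the first is in the side $+$ and the last is in the side $-$. Thus two consecutive representatives lie in different sides. They are not $(k+j)$-joined when $j$ is large, since the joining path would remain in $D\cap Q_7$. By Lemma \ref{joined} (i), they are the ends of a lock $e'$ of level $k+j$. One side of $e'$ is contained in each side of $e$. Lemma \ref{sides}, applied to $e'$, now gives (L2).

For the second statement, pass to a subsequence such that $\Rh\setminus U_i^\pm$ converges in the Hausdorff metric. Let $U^\pm$ be the component of the complement of the limit that contains $B^\pm$. Compact subsets of $U^\pm$ lie in $U_i^\pm$ for large $i$, so $U^+$ and $U^-$ are disjoint. For fixed $j$ and $\gamma$, one member of $\mathcal P_j$ serves in (L2) for infinitely many $i$, and it also serves for the limit.

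To verify (L1), let $y\in Q_7$ and let $j$ be large. For each $i$, some representative $j$ levels below the lock lies within $CN^{-j}$ of $y$. It belongs to one of the sides, say to $U_i^+$ for infinitely many $i$. Connect it to the center of $B^+$ by the polygonal path through the centers of the intermediate balls of the tree. These balls are at most $j$ levels below the lock. Hence a neighborhood of the path, of radius depending only on $j$ and $n$, lies in $U_i^+$. A Hausdorff limit of these paths is a continuum in $U^+$ that comes within $CN^{-j}$ of $y$. Letting $j\to\infty$ proves (L1).
\end{proof}

The following is the main property of locks. Since the sides fill $Q_7$, a motion that keeps them disjoint carries one side into its own closure. It can therefore be iterated, and its iterates would pull a linked pair apart.

\begin{proposition}\label{nomotion}
For each $K\geq1$, there is a neighborhood $\mathcal N$ of the identity in $\Mob$ with the following property. If $(U^+,U^-)$ is a lock pair, $\Phi\in\mathcal F_K$, $m\in\mathcal N$, and
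$$
m\Phi(U^+)\cap\Phi(U^-)=\emptyset,
$$
then $m$ is the identity.
\end{proposition}

\begin{proof}
Choose a compact symmetric neighborhood $\mathcal V$ of the identity that contains no nontrivial subgroup. We take it so small that $\mu\Phi(\overline{Q_{6.5}})\subset\Phi(Q_7)$ for all $\mu\in\mathcal V^2$ and $\Phi\in\mathcal F_K$. The set $\mathcal W=\mathcal V^2\setminus\operatorname{int}\mathcal V$ is compact and does not contain the identity.

The fixed point set of $\mu\in\mathcal W$ is finite or is a sphere of codimension at least two. It is nowhere dense and does not separate the domain $\Phi(Q_6)$. By the compactness of $\mathcal W\times\mathcal F_K$, there is thus $\tau>0$ such that every $(\mu,\Phi)$ has an admissible path $\gamma_{\mu,\Phi}$ with
\begin{equation}\label{moves}
|\mu\Phi(x)-\Phi(x)|\geq\tau\qquad(x\in\gamma_{\mu,\Phi}).
\end{equation}
Fix $j\geq j_0$ so that $C_1N^{-j}<1/2$ and
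\begin{equation}\label{small}
\diam\mu\Phi(B(x,C_1N^{-j}))<\tau/3\qquad(x\in Q_6,\ \mu\in\mathcal V^2,\ \Phi\in\mathcal F_K).
\end{equation}
There is $\tau'>0$ such that $|\Phi(y)-\Phi(y')|\geq\tau'$ whenever $\Phi\in\mathcal F_K$, $y'\in Q_7$, and $|y-y'|\geq N^{-j}/4$. Choose $\mathcal N\subset\mathcal V$ so that its elements move the points of all the sets $\Phi(Q_7)$ by less than $\tau'$.

Suppose that $m\neq\id$ satisfies the hypothesis, and put $F=\Phi(\overline{U^+})$. The open set $m\Phi(U^+)$ misses $\Phi(\overline{U^-})$. By (L1), its intersection with $\Phi(Q_7)$ lies in $F$. Since $\Phi(Q_7)$ is open, taking closures gives
\begin{equation}\label{monotone}
m(F)\cap\Phi(Q_7)\subset F.
\end{equation}
Let $J$ be the least positive integer with $m^J\notin\mathcal V$. Then $m^J\in\mathcal W$. Apply (L2) to $\gamma_{m^J,\Phi}$ to obtain $x$ and $(A^+,A^-)$. By (L1) and (L2), $A^+\subset\overline{U^+}\cap Q_{6.5}$. Hence \eqref{monotone} shows inductively that
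$$
m^i\Phi(A^+)\subset F\cap\Phi(Q_7)\qquad(0\leq i\leq J).
$$

Consider the maps $\Theta_i(y,y')=m^i(y)-y'$ on $\Phi(A^+)\times\Phi(A^-)$. We have $|\Theta_i|\geq\tau'$ by (L2), and $|\Theta_{i+1}-\Theta_i|<\tau'$ by the choice of $\mathcal N$. They are therefore all homotopic in $\R^n\setminus\{0\}$. By \eqref{moves} and \eqref{small}, $\Theta_J$ is within $2\tau/3$ of a constant vector of length at least $\tau$, so it is null-homotopic. This is a contradiction, because $\Phi(A^+)$ and $\Phi(A^-)$ are linked.
\end{proof}

\section{Extension of nearly conformal mappings}\label{5}

In this section we fix $K\geq1$, and constants may depend on $n$ and $K$. Let $\Phi$ be a $K$-quasiconformal self-homeomorphism of $\Rh$ fixing $\infty$. Let $h$ be a quasiconformal embedding of $\Phi(D)$, and put $g=h\circ\Phi$.

\begin{definition}
For distinct $x,y\in\R^n$ with $B(x,2r)\cup B(y,2r)\subset D$, the {\it discrepancy} is
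$$
\delta_r(x,y)=\inf_{m\in\Mob}\ \sup_{z\in B(x,r)\cup B(y,r)}\frac{|m(g(z))-\Phi(z)|}{|\Phi(x)-\Phi(y)|}.
$$
For a lock $e=[a,b]$ of level $k$, we set $\delta(e)=\delta_{r_k}(a,b)$.
\end{definition}

The discrepancy is nondecreasing in $r$. It is unchanged when we rescale the source by a similarity, or post-compose $\Phi$ with a similarity and $g$ with a M\"obius transformation. We first show that a small discrepancy across a lock improves itself.

\begin{lemma}\label{gap}
There is $\eta_0>0$ such that, for every $\eta>0$, there is $\varepsilon>0$ with the following property. If $K(h)\leq1+\varepsilon$ and a lock $e$ satisfies $\delta(e)\leq\eta_0$, then $\delta(e)\leq\eta$.
\end{lemma}

\begin{proof}
Rescale by $T_e^{-1}$ and normalize so that $\Phi\in\mathcal F_K$. The ends $a,b$ of the lock are now fixed points of $\R^n$, and the two balls in the definition of $\delta(e)$ are fixed balls $V^\pm\Subset B^\pm$. By the compactness of $\mathcal F_K$, we can choose $\eta_0$ with two properties. First, under any mapping within $2\eta_0|\Phi(a)-\Phi(b)|$ of $\Phi$ on $V^\pm$, three fixed points of $V^\pm$ have uniformly separated images. Second, if $m^\pm\Phi$ is such a mapping for $m^\pm\in\Mob$ and for both signs, then $(m^-)^{-1}m^+\in\mathcal N$.

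If the lemma fails, there are data $\Phi_i$, $h_i$, $g_i$, $e_i$ with $K(h_i)\to1$ and $\eta<\delta(e_i)\leq\eta_0$. After post-composing with M\"obius transformations, we have $|g_i-\Phi_i|\leq2\eta_0|\Phi_i(a)-\Phi_i(b)|$ on $V^+\cup V^-$. Pass to a subsequence for which $\Phi_i\to\Phi$ and Lemma \ref{limit} provides a lock pair $(U^+,U^-)$. By Lemma \ref{liouville} and a diagonal argument, we may assume that $g_i\to m^\pm\Phi$ locally uniformly on $U^\pm$.

Since $g_i$ is injective, the last assertion of Proposition \ref{facts} (i) shows that $m^+\Phi(U^+)$ and $m^-\Phi(U^-)$ are disjoint. Proposition \ref{nomotion} gives $m^+=m^-$. Then $(m^+)^{-1}g_i\to\Phi$ uniformly on $V^+\cup V^-$, which contradicts $\delta(e_i)>\eta$.
\end{proof}

\begin{lemma}\label{chain}
For every $L\geq1$ and $\eta'>0$, there is $\eta>0$ with the following property. Let $K(h)\leq1+\eta$, and let $y_0,\dots,y_l$ be points with $l\leq L$ and $B(y_p,2r)\subset D$. Suppose that each step satisfies either $|y_p-y_{p+1}|\leq r$, or
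$$
|y_p-y_{p+1}|\leq Lr\quad\text{and}\quad\delta_r(y_p,y_{p+1})\leq\eta.
$$
If $|y_0-y_l|\geq r$, then $\delta_r(y_0,y_l)\leq\eta'$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples with $\eta\to0$, indexed by $i$. Normalize so that $r=1$, $y_0=0$, and $\Phi_i\in\mathcal F_K$. We may assume that $l$ and the type of each step are constant, and that the points and the mappings $\Phi_i$ converge.

For each step $p$, there are $m_{p,i}\in\Mob$ such that $m_{p,i}g_i-\Phi_i\to0$ uniformly on $B(y_p,1)\cup B(y_{p+1},1)$. For a step of the second type, this is the hypothesis. For a step of the first type, normalize at three points and apply Lemma \ref{liouville} on the connected union of the two limiting balls of radius $1.9$.

Comparing two consecutive steps on their common ball, we see that $m_{p,i}m_{p+1,i}^{-1}\to\id$. Hence $m_{0,i}g_i-\Phi_i\to0$ uniformly on all the balls, and $\delta_1(y_0,y_l)\to0$. This is a contradiction.
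\end{proof}

\begin{proposition}\label{alllocks}
For every $\eta'>0$, there is $\varepsilon>0$ such that $K(h)\leq1+\varepsilon$ implies $\delta(e)\leq\eta'$ for all locks $e$.
\end{proposition}

\begin{proof}
Let $e=[a,b]$ be a lock of level $k\geq2$. By Lemma \ref{joined} (ii), its ends are $k$-joined to points $x_{k-1}(z)$ and $x_{k-1}(z')$ with $|z-z'|\leq Cs_{k-1}$. Connect $z$ to $z'$ by a shortest lattice path and apply Lemma \ref{joined} (i) to each of its steps. After subdividing the joining paths, we obtain a chain from $a$ to $b$ as in Lemma \ref{chain}, with $r=r_k$ and $L=L(n)$. Each of its steps either has length at most $r_k$ or is a lock of level $k-1$. For $k=1$, there is such a chain with steps of the first kind only.

Let $\eta\leq\eta'$ be given by Lemma \ref{chain} for this $L$ and the bound $\eta_0$. Let $\varepsilon\leq\eta$ be given by Lemma \ref{gap} for this $\eta$. Suppose that all locks of level less than $k$ have discrepancy at most $\eta$. Then Lemma \ref{chain} gives $\delta(e)\leq\eta_0$ for every lock $e$ of level $k$, and Lemma \ref{gap} improves this to $\delta(e)\leq\eta$. The result follows by induction on $k$.
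\end{proof}

We can now prove the extension theorem.

\begin{theorem}\label{extension}
Let $n\geq3$, and let $D$ be the quasiconformal ball of Theorem \ref{domain}. For every $K\geq1$, there is $\varepsilon=\varepsilon(n,K)>0$ with the following property. If $\Phi$ is a $K$-quasiconformal self-homeomorphism of $\Rh$, then every $(1+\varepsilon)$-quasiconformal embedding $h:\Phi(D)\to\Rh$ extends to a quasiconformal self-homeomorphism of $\Rh$ with the same dilatation.
\end{theorem}

\begin{proof}
We may assume that $\varepsilon\leq1$ and that $\Phi$ and $h$ fix $\infty$. Then $g=h\circ\Phi$ is bounded on bounded subsets of $D$. For neighbors $z,z'\in s_k\Z^n$, put $x=x_k(z)$, $y=x_k(z')$, and $r=r_k$, and write $\omega(x)=\diam g(B(x,r))$. We claim that, if $\varepsilon$ is small enough, then
\begin{equation}\label{oscillation}
|g(x)-g(y)|\leq C(\omega(x)+\omega(y)).
\end{equation}

This is clear if $|x-y|<r$. Otherwise, $r\leq|x-y|\leq7s_k$. We can make $\delta_r(x,y)$ as small as we wish by the choice of $\varepsilon$. This follows from Proposition \ref{alllocks} if $[z,z']$ is a lock, and from Lemmas \ref{joined} (i) and \ref{chain} if it is not.

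Put $x'=x+r\mathbf e_1/2$ and $y'=y+r\mathbf e_1/2$. By quasisymmetry, the $\Phi$-images of the pairs $(x,y)$, $(x',y')$, $(x,x')$, and $(y,y')$ have comparable distances. When $\delta_r(x,y)$ is small, the same is true for $m\circ g$ with a suitable $m\in\Mob$. The M\"obius invariance of cross ratios yields
$$
|g(x)-g(y)|\,|g(x')-g(y')|\leq C\,|g(x)-g(x')|\,|g(y)-g(y')|.
$$
With $\Delta=|g(x)-g(y)|$, this implies $\Delta(\Delta-\omega(x)-\omega(y))\leq C\omega(x)\omega(y)$, and \eqref{oscillation} follows.

Define a step function by $g_k=g(x_k(z))$ on $z+[0,s_k)^n$. Since $|E|=0$, we have $g_k\to g$ almost everywhere, and the convergence is locally bounded. For fixed $k$, the balls $B(x_k(z),r_k)$ have bounded overlap. Using \eqref{oscillation}, Proposition \ref{facts} (iii), and the injectivity of $g$, we obtain
\begin{align*}
\int_{B(0,\rho)}\Bigl|\frac{g_k(x+s_k\mathbf e_p)-g_k(x)}{s_k}\Bigr|^n dx
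&\leq C\sum_{z\in s_k\Z^n,\ |z|\leq\rho+C}\omega(x_k(z))^n\\
&\leq C\,|g(D\cap B(0,\rho+C))|
\end{align*}
for every $\rho>0$ and $1\leq p\leq n$. The last quantity is finite and independent of $k$. The difference quotients converge to $\partial_pg$ in the sense of distributions, so $g\in W^{1,n}_{\rm loc}(\R^n,\R^n)$.

The distortion inequality holds almost everywhere. By Proposition \ref{facts} (iv), $g$ extends to a continuous open mapping of $\R^n$ with $|g(E)|=0$. If two points had the same image, then the images of disjoint neighborhoods of them would share an open set. A point of this set outside $g(E)$ would have two preimages in $D$, which is impossible. Thus $g$ is a quasiconformal self-homeomorphism of $\Rh$, and $g\circ\Phi^{-1}$ extends $h$. The dilatation is unchanged because $|\Phi(E)|=0$.
\end{proof}

\section{Structure of the deformation space}\label{6}

Fix a quasiconformal homeomorphism $f:\B\to D$. By sending a point of $E$ to $\infty$, we may also view it as a mapping of $\B$ into $\R^n$. We call a quasiconformal self-homeomorphism of $\Rh$ {\it global}. Since $E$ is a null set, a global mapping has the same dilatation as its restriction to $D$ or to any global image of $D$.

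\begin{theorem}\label{components}
For every $n\geq3$, the set
$$
X_f=\{[\Phi\circ f] \mid \Phi \text{ is global}\}
$$
is open and closed in $\mathcal Q_n$ and does not contain $[\id]$. Moreover, $\mathcal Q_n$ has at least continuum many connected components.
\end{theorem}

\begin{proof}
The set $X_f$ is open by Theorem \ref{extension}. Suppose that $[\Phi_i\circ f]\to[F]$. Then $\log K(\Phi_i)=d([\Phi_i\circ f],[f])$ is bounded, and $K(F\circ(\Phi_i\circ f)^{-1})\to1$. For large $i$, Theorem \ref{extension} extends $F\circ(\Phi_i\circ f)^{-1}$, so $[F]\in X_f$. Every mapping representing a point of $X_f$ has dense image, and hence $[\id]\notin X_f$.

The same argument applies to $f\circ O$ for $O\in SO(n)$. The sets $X_{f\circ O}$ are pairwise equal or disjoint. The distinct ones correspond to the cosets of the subgroup
$$
\Gamma=\{O\in SO(n) \mid f\circ O\circ f^{-1}\text{ extends to a global mapping}\}.
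$$
These extensions are $K(f)^2$-quasiconformal. By Proposition \ref{facts} (i), $\Gamma$ is closed and acts continuously on $\Rh$. It suffices to show that $\Gamma\neq SO(n)$, for then $SO(n)/\Gamma$ is a manifold of positive dimension.

Suppose that $\Gamma=SO(n)$. Choose $\rho_i\to1$ so that $f(\rho_i\mathbf e_n)$ converges to a point $p\in E$. The stabilizer of $p$ contains $SO(n-1)$, so its Lie algebra is $\mathfrak{so}(n-1)$ or $\mathfrak{so}(n)$. In the first case, the orbit of $p$ is a closed $(n-1)$-manifold in $E$. It separates $\Rh$ by the Jordan--Brouwer theorem, which is impossible because $D$ is dense and connected. In the second case, the spheres $f(\rho_i\partial\B)$ shrink to $p$. As they separate $f(0)$ from $E$, we obtain $E=\{p\}$, contrary to Theorem \ref{domain}.
\end{proof}

In particular, there is no family $f_t$ of quasiconformal embeddings of $\B$ from the identity to $f$ with $K(f_t\circ f_s^{-1})\to1$ as $t\to s$.

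By a {\it factorization} of a quasiconformal mapping we mean a representation $f_l\circ\dots\circ f_1$, where each $f_i$ is a quasiconformal homeomorphism between domains in $\Rh$. The intermediate domains are arbitrary.

\begin{corollary}\label{factor}
For every $M\geq1$, there is $\varepsilon>0$ such that $f$ has no factorization with
$$
K(f_i)\leq1+\varepsilon\quad\text{and}\quad K(f_i\circ\dots\circ f_1)\leq M\qquad(1\leq i\leq l).
$$
Consequently, if $l(\varepsilon)\in\mathbb N\cup\{\infty\}$ is the least number of $(1+\varepsilon)$-quasiconformal factors of $f$, then $\varepsilon\,l(\varepsilon)\to\infty$ as $\varepsilon\to0$.
\end{corollary}

\begin{proof}
Take $\varepsilon=\varepsilon(n,MK(f))$ from Theorem \ref{extension}. Given such a factorization, put $F_i=f_i\circ\dots\circ f_1$ and $F_0=\id$. If $F_i=\Phi_i\circ f$ with $\Phi_i$ global, then $K(\Phi_i)\leq MK(f)$. Hence $f_i^{-1}$ extends to a global mapping, and $[F_{i-1}]\in X_f$. Starting from $F_l=f$, we arrive at $[\id]\in X_f$, a contradiction. The last statement follows from $K(F_i)\leq e^{\varepsilon l}$.
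\end{proof}

In the plane, a $K$-quasiconformal mapping is a composition of $l$ mappings with dilatation $K^{1/l}$. For mappings between quasiconformal balls in space, no exponent less than $1$ can replace $1/l$.

\begin{corollary}\label{power}
For every $l\geq2$ and $0<\theta<1$, there is a quasiconformal homeomorphism $h$ between two quasiconformal balls, with $K(h)>1$, such that every factorization of $h$ with at most $l$ factors has a factor of dilatation greater than $K(h)^\theta$.
\end{corollary}

\begin{proof}
Suppose not. Start with $\Phi_0=\id$ and $h_0=f^{-1}$, which has no global extension. Assume that $\Phi_j$ is global and that $h_j$ is an embedding of $\Phi_j(D)$ with no global extension. Then $K(h_j)>1$, so $h_j$ has a factorization into at most $l$ mappings of dilatation at most $K(h_j)^\theta$.

Let $h_{j+1}$ be the first factor with no global extension. Let $\Phi_{j+1}$ be the composition of $\Phi_j$ with the extensions of the preceding factors. Then
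$$
\log K(h_j)\leq\theta^j\log K(f),\qquad \log K(\Phi_j)\leq\frac{l}{1-\theta}\log K(f)
$$
for all $j$. For large $j$, this contradicts Theorem \ref{extension}.
\end{proof}

We can also forget the mappings and compare only the domains. Following Gehring and V\"ais\"al\"a \cite{GV}, the distance between two quasiconformal balls is the infimum of $\log K(h)$ over all quasiconformal homeomorphisms $h$ between them.

\begin{corollary}\label{density}
For $n\geq3$, the global images of $D$ form an open subset of the space of quasiconformal balls. In particular, Jordan domains are not dense in this space. Moreover, no path of finite length joins $D$ to $\B$.
\end{corollary}

\begin{proof}
Openness follows from Theorem \ref{extension}, and no global image of $D$ is a Jordan domain because each is dense in $\Rh$. Suppose that a path of length less than $\ell$ joins $D$ to $\B$. By subdividing it, we obtain a finite sequence of mappings from $D$ to $\B$, each with dilatation at most $1+\varepsilon(n,e^\ell)$, whose dilatations have product at most $e^\ell$. Theorem \ref{extension} extends them one after another to global mappings. Then $\B$ is a global image of $D$, which is absurd.
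\end{proof}

\begin{remark}\label{scope}
The constant $\varepsilon(n,K)$ in Theorem \ref{extension} depends on $K$. Our results therefore do not exclude that, for each $\varepsilon>0$, the mapping $f$ is a finite composition of $(1+\varepsilon)$-quasiconformal mappings. They show that the dilatations of the partial compositions would then have to become unbounded as $\varepsilon\to0$. The argument uses the boundary of $D$ in an essential way, and it gives no obstruction for self-mappings of $\Rh$.
\end{remark}

\end{document}
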